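\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PF}{\mathbb{P}^{\mathrm{f}}_N}
\newcommand{\arm}{\mathcal{A}}
\newcommand{\marm}{\widehat{\mathcal{A}}}
\newcommand{\good}{\mathcal{G}}
\newcommand{\cur}{\mathfrak{n}}
\newcommand{\CLE}{\mathrm{CLE}}

\begin{document}

\title{Percolation on 2D critical Ising clusters beyond the FK point}
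\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Bernoulli bond percolation on the spin clusters of the critical Ising model on $\ZZ^2$: each edge between two $+$ spins is kept with probability $p$. The value $p_c = 2-\sqrt2$ produces the Fortuin--Kasteleyn (FK) clusters, described by $\CLE_{16/3}$, while $p=1$ produces the spin clusters, described by $\CLE_3$. A prediction going back to Coniglio and Klein says that every $p>p_c$ behaves like $p=1$ on large scales. This was known for $p$ close to $1$, by work of Chen and Xia.

We prove the prediction for all $p>p_c$, with a polynomial rate: in a box of size $n$, dilution leaves the macroscopic connections unchanged, except with probability at most $n^{-5/8+o(1)}$. It follows that the one-arm probabilities before and after dilution are comparable, and that the percolation threshold of the incipient infinite spin cluster is exactly $2-\sqrt2$.

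The rate comes from an induction on arm events with passage sites, which van den Berg and Nolin devised to control recoveries in forest fires. We run it for four Ising arms, with blocks playing the role of passage sites, and we start it using the results of Miller, Sheffield and Werner and of K\"ohler-Schindler and Lehmkuehler on CLE percolation.

\bigskip

\textit{Key words and phrases: critical Ising model, correlated percolation, arm events, incipient infinite cluster.}
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Take the Ising model on $\ZZ^2$ at its critical inverse temperature $\beta_c = \frac12\log(1+\sqrt2)$, and perform bond percolation on top of it. Every edge whose two endpoints have spin $+$ is kept with probability $p$, independently, and all other edges are discarded. We call the resulting connected components \emph{$p$-clusters}.

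Two values of $p$ are well understood. For $p=1$ one gets the spin clusters. Their boundaries converge to the conformal loop ensemble $\CLE_3$ \cite{BH}, and their one-arm exponent is $\frac5{96}$. For
\[ p_c := 1-e^{-2\beta_c} = 2-\sqrt2, \]
the Edwards--Sokal coupling gives the critical FK clusters with sign $+$. Their boundaries converge to $\CLE_{16/3}$ \cite{KS}, and their one-arm exponent is $\frac18$.

Coniglio and Klein \cite{CK} studied the whole family by renormalization group methods. In the picture that emerged from their work, and from \cite{SV,BKN,DBN}, the point $p_c$ is unstable, and the entire interval $(p_c,1]$ is attracted to the fixed point describing spin clusters, with irrelevant exponent $-\frac58$. This leads to the following problem.

\begin{quote}
\textbf{Problem.} \emph{Is it true that for every $p>p_c$, the $p$-clusters and the spin clusters agree on large scales?}
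\end{quote}

An affirmative answer is somewhat surprising. Critical spin clusters are fractals of zero density, and for $p$ near $p_c$ more than $40\%$ of their edges are removed. A critical cluster of Bernoulli percolation is shattered by any dilution, however small. The heuristic reason for the difference is that removing one edge has a visible effect only if four arms of alternating signs start from it. This has probability $n^{-21/8+o(1)}$ in a box of size $n$, and $\frac{21}8>2$. The argument is incomplete, because a positive fraction of the edges is removed at once. It also cannot be the whole story, since it does not see the value $p_c$.

The best previous result that we know of is due to Chen and Xia \cite{CX}, who were motivated by the scaling limit of the random current. They add to the Ising interfaces an independent Bernoulli percolation of intensity $t=1-p$, and show that the limit is still given by $\CLE_3$ when $t$ is below a certain level. Their proof is a comparison with the double random current, and it gives no rate. Such a comparison cannot approach the FK value $t=\sqrt2-1$, because the connection probabilities of the double current are the squares of those of the FK model.

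In this paper we answer the Problem affirmatively for all $p>p_c$, with the predicted exponent $\frac58$ in the error bound.

\subsection{Main results}

Let $\sigma$ be the critical Ising model on $\ZZ^2$, let $(U_e)$ be independent uniform variables on $[0,1]$, independent of $\sigma$, and let $\PP$ be their joint law. An edge $e$ is \emph{$p$-open} if both its endpoints have spin $+$ and $U_e\le p$. A \emph{$p$-path} is a path of $p$-open edges. A \emph{$+$ path} is a path of $+$ sites in which diagonal steps are also allowed. The words $p$-connected, $+$-connected and $+$ cluster refer to these two kinds of paths. Distances and diameters are taken in the norm $\|\cdot\|=\|\cdot\|_\infty$, and $B_n(x)$ is the ball of radius $n$ around $x$ in $\ZZ^2$, with $B_n=B_n(0)$.

The following event expresses that dilution has no macroscopic effect in a box.

\begin{definition}\label{def:good}
For $\theta\in(0,\frac12]$, let $\good_{p,\theta}(x,n)$ be the event that the two properties below hold.
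\begin{enumerate}
\item[(G1)] If a $+$ path starts from a site $y\in B_n(x)$ and reaches distance $n$ from $y$, then $y$ is $+$-connected in $B_{3n}(x)$ to a $p$-path which lies in $B_{3n}(x)$ and has diameter at least $\theta n$.
\item[(G2)] If two $p$-paths in $B_{4n}(x)$ have diameters at least $\theta n/2$ and are $+$-connected in $B_{4n}(x)$, then they are $p$-connected in $B_{5n}(x)$.
\end{enumerate}
We write $\good_p(n):=\good_{p,1/2}(0,n)$.
\end{definition}

\begin{theorem}\label{thm:main}
For all $p\in(p_c,1]$ and $\ve>0$, there exists $C$ such that for all $n\ge1$,
\[ \PP\big(\good_p(n)^c\big)\le C n^{-5/8+\ve}. \]
The same bound holds for the Ising model in any domain containing $B_{11n}$, with any boundary conditions.
\end{theorem}

In particular, paths and clusters are preserved up to a polynomially small relative error. We say that a path \emph{follows} another one at distance $r$ if they can be parametrized so as to stay within distance $r$ of each other.

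\begin{theorem}\label{thm:clusters}
Let $p>p_c$ and $\upsilon\in(\frac{16}{21},1)$. There exist $c,C>0$ such that, with $r=\lceil n^\upsilon\rceil$, the following holds with probability at least $1-Cn^{-c}$.
\begin{enumerate}[(i)]
\item Every $+$ path in $B_n$ of diameter at least $2r$ is followed at distance $6r$ by a $p$-path.
\item Every $+$ cluster contained in $B_n$ with diameter at least $2r$ contains exactly one $p$-cluster of diameter at least $r/2$, and their Hausdorff distance is at most $4r$.
\end{enumerate}
\end{theorem}

We can also phrase the result in the setting of \cite{CX}. Let $\cur_t$ be the set of dual edges $e^*$ such that the endpoints of $e$ have opposite spins or $U_e>1-t$. Then $\cur_0$ is the set of interfaces, $t=1-1/\cosh\beta_c$ gives the trace of the sourceless random current, and $t=\sqrt2-1$ gives the dual FK configuration. A set \emph{crosses} an annulus if it contains a path joining the two boundary components.

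\begin{corollary}\label{cor:loops}
Let $A$ be a closed polygonal annulus, and let $A'$ be another one, contained in the interior of $A$ and separating its two boundary components. For all $t<\sqrt2-1$ and $\ve>0$, there exists $C$ such that
\[ \PP\big(\cur_t\text{ crosses }nA,\text{ but }\cur_0\text{ does not cross }nA'\big)\le Cn^{-5/8+\ve}. \]
The same holds in any domain containing the $n$-neighborhood of $nA$, with any boundary conditions.
\end{corollary}

Since $\cur_0\subseteq\cur_t$, and $\cur_0$ converges to the nested $\CLE_3$ \cite{BH}, this identifies the annuli crossed by $\cur_t$ in the limit. The range of $t$ is optimal.

The rate in Theorem~\ref{thm:main} is good enough to control all scales simultaneously, even after conditioning on a long arm. Let $\pi(n)$, respectively $\pi_p(n)$, be the probability that a $+$ path, respectively a $p$-path, goes from $0$ to distance $n$. Let $\nu$ be any subsequential limit, as $N\to\infty$, of $\PP$ conditioned on the existence of a $+$ path from $0$ to distance $N$. Under $\nu$, the $+$ cluster of the origin is the \emph{incipient infinite spin cluster}.

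\begin{theorem}\label{thm:iic}
\begin{enumerate}[(i)]
\item For all $p>p_c$, there exists $c(p)>0$ such that $c(p)\,\pi(n)\le\pi_p(n)\le\pi(n)$ for all $n\geq 1$. In particular, $\pi_p(n)=n^{-5/96+o(1)}$.
\item $\nu$-almost surely, the critical parameter for Bernoulli bond percolation on the incipient infinite spin cluster equals $2-\sqrt2$. More precisely, this cluster contains no infinite $p_c$-cluster, and for each $p>p_c$ it almost surely contains exactly one infinite $p$-cluster.
\end{enumerate}
\end{theorem}

Our constants are not explicit in $p$, and we do not treat the regime $p\searrow p_c$. The crossover exponent $\frac{13}{24}$ conjectured in \cite{SV} suggests the following.

\begin{question}
Is it true that $\inf_n \pi_p(n)/\pi(n)=(p-p_c)^{7/52+o(1)}$ as $p\searrow p_c$?
\end{question}

\subsection{Additional remarks on the proofs}

\subsubsection{Arm events with passage sites}

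Kiss, Manolescu and Sidoravicius \cite{KMS} showed that the barrier left by burning a critical percolation cluster resists a small density of recoveries. A path through the barrier has to use recovered \emph{passage sites}, and each of these is surrounded by six arms until the next one is met. Van den Berg and Nolin \cite[Section~5.1]{BN} reorganized this argument around one idea, which is the one that we borrow. They make the passage sites part of the definition of the arm event. The enlarged event then reproduces itself around each passage site, so that its probability can be bounded by induction over scales. The induction closes because passage sites are rare and the arm exponent exceeds $2$.

Here the barrier is a $+$ cluster, the damage is dilution, and the relevant exponent is $\frac{21}8$. Three changes are needed. First, removed edges are not rare, so we use as passage sites the blocks in which the event of Definition~\ref{def:good} fails. Second, these blocks depend on the spins, so independence has to be replaced by mixing. Third, we extract the arms from a minimal cut rather than from a geodesic, which avoids most of the planar topology. The outcome, Theorem~\ref{thm:cut}, applies to any family of rare local defects.

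\subsubsection{Starting the induction}

We need one scale at which bad blocks are rare, and this is where the assumption $p>p_c$ enters. By \cite{MSW,KSL}, two large FK clusters in the same spin cluster are joined by a bounded chain of large FK clusters that nearly touch. We show that consecutive clusters in the chain touch at many places, so that any increase of $p$ glues them together. Two further arguments make this statement local, and extend it from FK clusters to arbitrary paths. This step relies on conformal invariance through \cite{MSW,KSL}, and by itself it gives no rate.

\subsection{Related works}

The induction in \cite{BN} is itself related to stability proofs for near-critical percolation, such as \cite[Lemma~8.4]{GPS}. Passage-site arguments have also been used by Gao, Nolin and Qian \cite{GNQ}, for level sets of loop soups and of the Gaussian free field. Good events of the form (G1)--(G2) are classical in supercritical percolation \cite{Pi}. The difference here is that they hold relative to a random fractal.

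The results of \cite{KSL} cover all cluster weights $q\in[1,4)$, given the convergence of FK loops, and such convergence has recently been announced in \cite{OAI}. However, we use the monotonicity of the Ising model in its boundary conditions at several places.

\begin{question}
Do Theorems~\ref{thm:main} and \ref{thm:iic} have analogs for the three-state Potts model, with threshold $\sqrt3/(1+\sqrt3)$?
\end{question}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} lists the known results that we use. In Section~\ref{sec:good} we show that large boxes are likely to be good. Section~\ref{sec:stab} contains the induction with passage blocks, and the main results are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries: the 2D Ising model at criticality}\label{sec:prelim}

We fix some notation in Section~\ref{sec:notation}, and then state the inputs from the literature in Section~\ref{sec:known}.

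\subsection{Notation}\label{sec:notation}

Paths need not be self-avoiding. We write $A_{m,n}(x):=\{y\in\ZZ^2: m\le\|y-x\|\le n\}$, and $A_{m,n}=A_{m,n}(0)$. An event \emph{depends on} a set $V$ if it is determined by the spins in $V$ and by the variables $U_e$ of the edges inside $V$. For instance, $\good_{p,\theta}(x,n)$ depends on $B_{5n}(x)$.

The edges whose endpoints have equal spins and which satisfy $U_e\le p_c$ form a critical FK configuration. Given this configuration, its clusters have independent uniform signs, and the $p_c$-clusters are those with sign $+$. We let $\PF$ be the law of the model on $B_{3N}$ with free boundary conditions.

The \emph{four-arm event} $\arm(x;m,n)$ is the event that $A_{m,n}(x)$ is crossed, from its inner to its outer boundary, by two $+$ paths which are not $+$-connected in $A_{m,n}(x)$. By planar duality, these two paths are then separated by two nearest-neighbor crossings with sign $-$.

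\subsection{Known results}\label{sec:known}

\begin{enumerate}[(i)]

\item \emph{Monotonicity.} The Ising model has the domain Markov property, and it is increasing in its boundary conditions. Under any boundary conditions, events that are increasing in $\sigma$ and decreasing in $U$ are positively correlated (FKG).

\item \emph{RSW bounds} \cite{DHN}. Fix $\rho\ge1$. Let $R$ be a rectangle or a square annulus whose dimensions lie in $[n/\rho,\rho n]$, with $n$ large. Consider any domain containing the $n/\rho$-neighborhood of $R$, with any boundary conditions. Then a $p_c$-open crossing of the rectangle in a given direction, or a $p_c$-open circuit in the annulus, exists with probability at least $c(\rho)>0$. The same holds with $+$ and $-$ exchanged.

\item \emph{Mixing.} There exists $C_0$ such that if $E$ depends on $B_n(x)$, then its probabilities under any two boundary conditions outside $B_{2n}(x)$ differ by a factor at most $C_0$. In particular, if $F$ depends on the complement of $B_{2n}(x)$,
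\begin{equation}\label{eq:mix}
\PP(E\cap F)\le C_0\,\PP(E)\,\PP(F).
\end{equation}
We recall the short argument. Let $Z(\tau,\xi)$ be the partition function of $B_{2n}\setminus B_n$, with spins $\tau$ inside and $\xi$ outside. The function $\log Z$ is supermodular, so $g_\xi:=Z(\cdot,\xi)/Z(\cdot,-)$ and $g_+/g_\xi$ are increasing in $\tau$. Hence $\max g_\xi/\min g_\xi\le g_+(+)/g_+(-)$. This last ratio is the inverse square of the probability that the annulus has no open crossing under the wired FK measure, and it is bounded by \cite{DHN}.

\item \emph{One arm.} We have $\pi_{p_c}(n)\asymp n^{-1/8}$ \cite{DHN}, and $\pi(n)=n^{-5/96+o(1)}$ \cite{SSW,LSYZ}.

\item \emph{Four arms} (\cite{Wu}, and \cite[Theorem~1.1]{KSL}). The probability that $A_{m,n}$ is crossed by four disjoint nearest-neighbor paths of alternating signs is
\begin{equation}\label{eq:4arm}
(m/n)^{21/8+o(1)}\quad\text{as }n/m\to\infty,\ m\ge4.
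\end{equation}

\item \emph{Six FK arms.} There exist $c,C>0$ such that, in the FK configuration, the probability that $A_{m,n}$ is crossed by six disjoint arms of types open, dual, dual, open, dual, dual is at most
\begin{equation}\label{eq:6arm}
C(m/n)^{2+c}.
\end{equation}
Indeed, the five-arm exponent equals $2$, and an additional arm costs a positive power; see \cite[Corollary~1.5]{CDH} and \cite[Section~6]{DMT}.

\item \emph{Scaling limit.} Under $\PF$, after rescaling by $1/N$, the boundaries of the FK clusters converge to a nested $\CLE_{16/3}$ \cite{KS}. Each macroscopic FK cluster thus converges to a compact set, its \emph{gasket}, which carries a sign. Put two gaskets in the same class if they are joined by a finite chain of gaskets of the same sign in which consecutive ones intersect. The closures of these classes are the continuum spin clusters of \cite{MSW}. By \cite[Theorem~4.2]{KSL}, the spin interfaces converge to the boundaries of the continuum spin clusters, jointly with the signed FK loops. This holds whether or not diagonal steps are allowed between $+$ sites.

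\end{enumerate}

We use (vii) only through the following consequence.

\begin{lemma}\label{lem:chain}
For all $\theta,\delta>0$ there exists $\theta'\in(0,\theta]$ with the following property. For every $u>0$ and all large $N$, with $\PF$-probability at least $1-\delta$: if a $+$ cluster is contained in $B_N$, then any two $p_c$-clusters in it with diameters at least $\theta N$ are joined by a chain of $p_c$-clusters of diameters at least $\theta'N$, in which consecutive clusters are within distance $uN$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Realize the convergence in (vii) almost surely. There are finitely many gaskets with sign $+$ and diameter at least $\theta/2$. Consider two of them. If they are in different classes, they are separated by a boundary component of a continuum spin cluster. For large $N$, the corresponding FK clusters are then separated by an interface, and lie in different $+$ clusters. If they are in the same class, fix a finite chain between them. Consecutive FK clusters of the corresponding discrete chain are at distance $o(N)$. It remains to choose $\theta'$ so that, with probability at least $1-\delta/2$, all gaskets in these finitely many chains have diameter larger than $\theta'$.
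\end{proof}

\section{Geometric considerations on good boxes}\label{sec:good}

We first explain in Section~\ref{sec:follow} how good boxes are used. We then attach large FK clusters to arbitrary paths in Section~\ref{sec:anchor}, and glue such clusters to each other in Section~\ref{sec:glue}. These steps are combined in Section~\ref{sec:seed}.

\subsection{Following a $+$ path}\label{sec:follow}

Fix $p$, $\theta$ and an integer $\ell\ge2$. For a site $y$, let $x(y)$ be the point of $\ell\ZZ^2$ such that $y\in x(y)+(-\frac\ell2,\frac\ell2]^2$. We call $y$ \emph{regular} at scale $\ell$ if $\good_{p,\theta}(x(y),\ell)$ occurs.

\begin{lemma}\label{lem:follow}
To each regular site $y$ whose $+$ cluster has diameter at least $2\ell$, one can associate a $p$-path $Q_y\subseteq B_{3\ell}(x(y))$ of diameter at least $\theta\ell$, which is $+$-connected to $y$ in that box, in such a way that:
\begin{enumerate}[(i)]
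\item every $p$-path through $y$ of diameter at least $\theta\ell$ is $p$-connected to $Q_y$ in $B_{5\ell}(x(y))$;
\item if $y,y'$ are two such sites and $\|y-y'\|=1$, then $Q_y$ and $Q_{y'}$ are $p$-connected in $B_{5\ell}(x(y))$.
\end{enumerate}
Consequently, a $+$ path of such sites is followed at distance $6\ell$ by a $p$-path that meets all the corresponding $Q_y$. This $p$-path is closed if the $+$ path is closed.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:follow}]
The path $Q_y$ is provided by (G1). A $p$-path as in (i) contains a sub-path through $y$, inside $B_\ell(y)$, of diameter at least $\theta\ell/2$, so (G2) applies. For (ii), note that $\|x(y)-x(y')\|\le\ell$. Hence $Q_y$ and $Q_{y'}$ lie in $B_{4\ell}(x(y))$ and are $+$-connected there, and (G2) applies again. For the last claim, choose a base point on each $Q_y$, and concatenate the connections given by (ii).
\end{proof}

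\subsection{Large FK clusters along paths}\label{sec:anchor}

\begin{lemma}\label{lem:anchor}
For all $p\ge p_c$, $s\in(0,1]$ and $\delta>0$, there exists $\theta>0$ such that for all large $n$, the following holds with probability at least $1-\delta$, for every $y\in B_{4n}$.
\begin{enumerate}[(a)]
\item If a $+$ path goes from $y$ to distance $sn$, then $y$ is $+$-connected in $B_{sn}(y)$ to a $p_c$-path which lies in $B_{sn}(y)$ and has diameter at least $\theta n$.
\item The same is true with ``$p$-path'' and ``$p$-connected'' in place of ``$+$ path'' and ``$+$-connected''.
\end{enumerate}
Moreover, the number of $p_c$-clusters of diameter at least $sn$ that meet $B_{2n}$ has a second moment bounded uniformly in $n$, under $\PP$ and under $\PP_n^{\mathrm f}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:anchor}]
We treat (a) and (b) together. The words crossing and cluster refer to $+$ paths in the first case, and to $p$-paths in the second.

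Let $m=\lfloor sn/10\rfloor$, and let $z\in m\ZZ^2$ satisfy $\|y-z\|\le m/2$. A path from $y$ to distance $sn$, stopped when it reaches the boundary of $B_{2m}(z)$, crosses in the short direction one of the four $m\times4m$ rectangles covering $A_{m,2m}(z)$. The number of such rectangles is bounded in terms of $s$. It is thus enough to consider $R=[0,m]\times[0,4m]$ and $w=\lceil\theta n\rceil$, and to prove the following: if $\theta$ is small, then with probability close to $1$, every cluster of $R$ crossing from left to right meets a $p_c$-path whose diameter is between $w$ and $6w$.

Each crossing cluster has a lowest crossing, which we view as a simple polygonal curve. For a fixed curve $\gamma$, let $L_\gamma$ be the event that $\gamma$ is the lowest crossing of a crossing cluster. This event, and the rank of the cluster counted from the bottom, depend only on the part of $R$ on and below $\gamma$.

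Let $B$ be a rectangle inside the strip $(0,m)\times\ZZ$, and let $B^\uparrow$ be the set of its sites above $\gamma$. Condition on $L_\gamma$, on the spins outside $B^\uparrow$, and on $U_e$ for the edges with no endpoint in $B^\uparrow$. Every neighbor of $B^\uparrow$ is in $B^\uparrow$, outside $B$, or on $\gamma$, where the spin is $+$. Hence the spins in $B^\uparrow$ dominate the restriction to $B^\uparrow$ of the Ising model on $B$ with $-$ boundary conditions. We can therefore couple our configuration with a copy $(\sigma',U')$ of the latter model so that:
\begin{equation}\label{eq:couple}
\text{every edge with an endpoint in $B^\uparrow$ that is $p_c$-open for $(\sigma',U')$ is $p_c$-open.}
\end{equation}

First take $B=[\frac m4,\frac{3m}4]\times[-m,5m]$. By RSW, with probability at least $c$, $(\sigma',U')$ has a vertical $p_c$-crossing of $[\frac m3,\frac{2m}3]\times[0,4m]$. By \eqref{eq:couple}, its part after the last visit to $\gamma$ connects $\gamma$ to the top of $R$, so there is no higher crossing cluster. The number of crossing clusters therefore has geometric tails. This gives the last claim of the lemma (using mixing for $\PP_n^{\mathrm f}$), as well as $\sum_\gamma\PP(L_\gamma)\le1/c$.

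Next, let $J=\lfloor m/(11w)\rfloor-1$. For $1\le j\le J$, let $v_j$ be a highest site of $\gamma$ with abscissa in $[11wj-2w,11wj+2w]$. The boxes $B_{3w}(v_j)$ are disjoint. By the choice of $v_j$, one of the two rectangles
\[ v_j+[0,2w]\times[1,2w],\qquad v_j+[-2w,0]\times[1,2w] \]
lies above $\gamma$. Apply the coupling in $B=B_{3w}(v_j)$. With probability at least $c$, $(\sigma',U')$ has a $p_c$-circuit around $v_j$ in $A_{w+1,2w}(v_j)$. This circuit contains an arc of diameter at least $w$ inside that rectangle, and it meets $\gamma$. Extend the arc along the circuit until it first meets $\gamma$. By \eqref{eq:couple}, we obtain a $p_c$-path in $B$, attached to $\gamma$, with diameter at least $w$.

Each of these $J$ trials succeeds with conditional probability at least $c$, given the others. The probability that some crossing cluster meets no suitable path is thus at most $\sum_\gamma\PP(L_\gamma)(1-c)^J\le c^{-1}(1-c)^J$, which is small when $\theta$ is small.
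\end{proof}

\subsection{Gluing FK clusters}\label{sec:glue}

\begin{lemma}\label{lem:glue}
For all $p>p_c$, $\theta\in(0,1)$ and $\delta>0$, there exists $u>0$ such that for all large $N$, with $\PF$-probability at least $1-\delta$: any two $p_c$-clusters $K\subseteq B_N$ and $K'$, with diameters at least $\theta N$ and within distance $uN$ of each other, are $p$-connected.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
A \emph{contact} between distinct clusters $K$ and $K'$ is a pair $(x,x')\in K\times K'$ with $\|x-x'\|=1$.

\emph{Step 1: many contacts produce a connection.} Condition on two given subgraphs $K,K'$ being $p_c$-clusters, and assume that they have $k$ contacts at mutual distances at least $10$. The remaining spins then form an Ising model with free boundary conditions on the complement of $K\cup K'$. In particular, each of them is $+$ with probability at least $c_1:=(1+e^{8\beta_c})^{-1}$, whatever the other ones are. Given all spins, the edges that leave $K$ or $K'$ and end at a $+$ site are $p$-open independently, with probability $\eta:=(p-p_c)/(1-p_c)$.

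At each contact, $K$ and $K'$ are joined either by one edge, or by two edges through a site outside $K\cup K'$. They thus fail to be $p$-connected with conditional probability at most $(1-c_1\eta^2)^k$. We sum over the pairs $(K,K')$ with $K\subseteq B_N$ and diameters at least $\theta N$, using the second moment bound in Lemma~\ref{lem:anchor}. For $k$ large, we get that with probability at least $1-\delta/2$, every such pair with $k$ separated contacts is $p$-connected. We fix this $k$.

\emph{Step 2: nearby clusters have many contacts.} Set $u_0=\theta/4$, and choose $u_j\le u_{j-1}/100$ successively, for $1\le j\le k$, so that $u_j^{-2}(u_j/u_{j-1})^{2+c}$ is as small as we wish. By \eqref{eq:6arm}, mixing and a union bound, we can ensure that with probability at least $1-\delta/2$, none of the annuli
\[ A_{3u_jN,\,u_{j-1}N/2}(z),\qquad 1\le j\le k,\quad z\in\lfloor u_jN\rfloor\ZZ^2\cap B_{2N}, \]
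is crossed by six arms as in \eqref{eq:6arm}.

Let $u=u_k$, and let $x\in K$ be within distance $uN$ of $K'\neq K$. For each $j$, take an annulus as above with $\|z-x\|\le u_jN$. Both $K$ and $K'$ cross it. Take a crossing component of each. Each of these two components contains an open arm, and is bordered on both sides by a dual arm made of faces incident to it. If there were no contact in the annulus, no face would be incident to both components, and these six arms would be disjoint. So each of the $k$ annuli contains a contact. For large $N$, these annuli are at mutual distances larger than $10$, and Step~1 applies.
\end{proof}

\subsection{Good boxes are likely}\label{sec:seed}

\begin{proposition}\label{prop:seed}
For all $p>p_c$ and $\delta>0$, there exists $\theta\in(0,\frac12]$ such that $\PP(\good_{p,\theta}(0,n))\ge1-\delta$ for all large $n$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:seed}]
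Lemma~\ref{lem:anchor}(a), with $s=1$, provides $\theta\le\frac12$ such that (G1) holds with probability at least $1-\delta/3$. Lemma~\ref{lem:anchor}(b), with $s=\theta/4$, then provides $\theta_1$ such that the following has probability at least $1-\delta/3$: every $p$-path in $B_{4n}$ of diameter at least $\theta n/2$ is $p$-connected in $B_{4.2n}$ to a $p_c$-path in $B_{4.2n}$ of diameter at least $\theta_1n$.

To obtain (G2), it remains to show that $\PP(E)\to0$ as $n\to\infty$, where $E$ is the event that there are two $p_c$-paths in $B_{4.2n}$, with diameters at least $\theta_1n$, which are $+$-connected in $B_{4.2n}$ but not $p$-connected in $B_{5n}$.

Let $N=5n$, and let $O$ be the event that $A_{4.5n,4.8n}$ contains a nearest-neighbor circuit of $-$ spins around the origin. Condition on $U$ and on the spins outside $V=A_{4.3n,5n}$. Then $E$ and $O$ are both decreasing in the spins of $V$, and $O$ has conditional probability at least $c$ by RSW. Mixing and the FKG inequality give
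\[ \PP(E)\le C_0\,\PF(E)\le C_0c^{-1}\,\PF(E\cap O). \]
On $E\cap O$, the two paths belong to one $+$ cluster, which is contained in $B_N$, and they are not $p$-connected at all.

Fix $\delta'>0$. Take $\theta'$ from Lemma~\ref{lem:chain} applied with $(\theta_1/5,\delta')$, and then $u$ from Lemma~\ref{lem:glue} applied with $(\theta',\delta')$. Assume that $E\cap O$ and the events in both lemmas occur. The $p_c$-clusters of the two paths are then the ends of a chain $K_0,\dots,K_j$ as in Lemma~\ref{lem:chain}. If $K_i$ is $p$-connected to $K_0$, it lies in the $+$ cluster of $K_0$, hence in $B_N$, and Lemma~\ref{lem:glue} shows that $K_{i+1}$ is $p$-connected to $K_i$. So $K_j$ is $p$-connected to $K_0$, which is a contradiction. Hence $\PF(E\cap O)\le2\delta'$ for all large $n$.
\end{proof}

The estimate \eqref{eq:4arm} is stated for nearest-neighbor arms. We need it for the slightly larger event $\arm$, and we include the deduction for completeness.

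\begin{lemma}\label{lem:4arm}
For all $a\in(0,\frac{21}8)$, there exists $C_a$ such that $\PP(\arm(x;m,n))\le C_a(m/n)^a$ for all $x$ and all $1\le m<n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:4arm}]
Fix a large integer $\rho$, and let $\ell=\lfloor m/20\rfloor$. By Proposition~\ref{prop:seed} with $p=1$, there are $\theta$ and $m_0$ such that for $m\ge m_0$, all sites of $B_{\rho m}$ are regular at scale $\ell$ with probability at least $1-\rho^{-3}$.

Assume that this holds, and that $\arm(0;m,\rho m)$ occurs. From each of the two $+$ paths, extract a crossing of $A_{3m/2,(\rho-1/2)m}$, and apply Lemma~\ref{lem:follow} to it. We obtain two nearest-neighbor crossings of $A_{2m,(\rho-1)m}$ with sign $+$, which are not $+$-connected in $A_{m,\rho m}$. By duality, the event in \eqref{eq:4arm} occurs in $A_{2m,(\rho-1)m}$. Hence, if $\rho$ is large enough,
\[ C_0\,\PP\big(\arm(0;m,\rho m)\big)\le(3\rho)^{-a}\quad\text{for all }m\ge m_0. \]
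The lemma follows by applying \eqref{eq:mix} to the annuli $A_{m_k,\rho m_k}$, where $m_k=(3\rho)^k(m\vee m_0)$.
\end{proof}

\section{Stability of $+$ connections under rare defects}\label{sec:stab}

This section is the core of the quantitative argument. In Section~\ref{sec:induction} we bound a four-arm event with passage blocks, following the scheme of \cite[Section~5.1]{BN}. In Section~\ref{sec:cuts} we show that this event occurs whenever defects destroy a macroscopic connection.

Throughout, $\ell\ge2$ is an integer, and we identify $b\in\ZZ^2$ with the \emph{block} of sites $\ell b+(-\frac\ell2,\frac\ell2]^2$. A \emph{defect field of density $\delta$} is a family of events $(D_b)_{b\in\ZZ^2}$ such that $D_b$ depends on $B_{5\ell}(\ell b)$ and $\PP(D_b)\le\delta$. The block $b$ is \emph{defective} if $D_b$ occurs.

\subsection{Four-arm events with passage blocks}\label{sec:induction}

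\begin{definition}\label{def:marm}
Let $x\in\ZZ^2$ and $16\le m<n$. The event $\marm(x;m,n)$ occurs if there is a (possibly empty) set $S\subseteq A_{m,n}(x)$ of defective blocks, called \emph{passage blocks}, with the following property. For all $y\in S\cup\{x\}$ and all integers $1\le r<s$ such that $A_{r,s}(y)\subseteq A_{m,n}(x)\setminus S$, the event $\arm(\ell y;\ell r,\ell s)$ occurs.
\end{definition}

\begin{remark}\label{rem:marm}
The following facts are immediate, the last two by intersecting $S$ with the smaller annulus.
\begin{enumerate}[(a)]
\item $\marm(x;m,n)$ depends on $A_{\ell(m-5),\ell(n+5)}(\ell x)$.
\item $\marm(x;m,n)\subseteq\marm(x;m',n')$ whenever $m\le m'<n'\le n$.
\item If $\marm(x;m,n)$ occurs with the set $S$, and $y\in S$, then $\marm(y;m',n')$ occurs whenever $A_{m',n'}(y)\subseteq A_{m,n}(x)$.
\end{enumerate}
\end{remark}

\begin{theorem}\label{thm:marm}
For all $a\in(2,\frac{21}8)$, there exist $\delta_a>0$ and $K_a$ such that for every $\ell\ge2$, every defect field of density $\delta_a$, and all $x\in\ZZ^2$ and $4\le i<j$,
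\begin{equation}\label{eq:marm}
\PP\big(\marm(x;2^i,2^j)\big)\le K_a\,2^{-a(j-i)}.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:marm}]
Set $K=K_a:=2^{10a+1}(C_a\vee1)$, with $C_a$ as in Lemma~\ref{lem:4arm}. The bound is trivial when $j-i\le10$. We argue by induction, first on $j$ and then on $j-i$, for all centers at once. So let $j-i\ge11$, and let the density be $\delta$.

By Lemma~\ref{lem:4arm},
\begin{equation}\label{eq:term1}
\PP\big(\arm(\ell x;\ell2^{i+5},\ell2^{j-5})\big)\le C_a2^{10a}\,2^{-a(j-i)}\le\tfrac12K\,2^{-a(j-i)}.
\end{equation}
Suppose that $\marm(x;2^i,2^j)$ occurs with a set $S$, but that the event in \eqref{eq:term1} does not. Then $S$ contains a block $y\in A_{2^{i+5},2^{j-5}}(x)$. Let $k$ be such that $2^k\le\|y-x\|<2^{k+1}$, so that $9\le i+5\le k\le j-5$. By Remark~\ref{rem:marm}(b) and (c), the four events
\[ E_1=\marm(x;2^i,2^{k-3}),\qquad E_2=\marm(x;2^{k+4},2^j),\qquad E_3=\marm(y;2^4,2^{k-3}),\qquad D_y \]
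all occur.

We now decouple them, using Remark~\ref{rem:marm}(a). The event $D_y$ depends on $B_{5\ell}(\ell y)$, and $E_3$ on the complement of $B_{10\ell}(\ell y)$. Their intersection depends on $B_{\ell2^{k-2}}(\ell y)$, while $E_1\cap E_2$ depends on the complement of $B_{\ell2^{k-1}}(\ell y)$. Finally, $E_1$ depends on $B_{\ell2^{k-2}}(\ell x)$, and $E_2$ on the complement of $B_{\ell2^{k-1}}(\ell x)$. Three applications of \eqref{eq:mix}, followed by the induction hypothesis for $E_1$, $E_2$ and $E_3$, give
\begin{align*}
\PP(E_1\cap E_2\cap E_3\cap D_y)&\le C_0^3\,\delta\,K^3\,2^{-a(k-3-i)}\,2^{-a(j-k-4)}\,2^{-a(k-7)}\\
&=2^{14a}C_0^3\,\delta\,K^3\,2^{-a(j-i)}\,2^{-ak}.
\end{align*}
For each $k$ there are at most $16\cdot4^k$ choices for $y$. Together with \eqref{eq:term1}, this yields
\[ \PP\big(\marm(x;2^i,2^j)\big)\le K\,2^{-a(j-i)}\Big(\tfrac12+2^{14a+4}C_0^3K^2\,\delta\sum_{k\ge9}2^{(2-a)k}\Big). \]
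The series converges because $a>2$. We can thus choose $\delta=\delta_a$, depending only on $a$, so that the last factor is at most $1$. This closes the induction.
\end{proof}

\subsection{Minimal cuts}\label{sec:cuts}

\begin{theorem}\label{thm:cut}
Let $a\in(2,\frac{21}8)$. There exists $C$ such that for every $\ell\ge2$, every defect field of density $\delta_a$, and every $n\ge2^{10}\ell$, the following holds with probability at least $1-C(\ell/n)^{a-2}$, for both $h=2$ and $h=4$. If two disjoint $+$ paths $P_1,P_2\subseteq B_{hn}$ have diameters at least $n/8$ and are $+$-connected in $B_{hn}$, then they are joined by a $+$ path in $B_{(h+1/2)n}$ none of whose sites, endpoints included, lies in a defective block.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Let $j\ge5$ be such that $n/64<\ell2^j\le n/32$. We show that if the conclusion fails, then $\marm(b;16,2^j)$ occurs for some block $b$ meeting $B_{4n}$. There are $O((n/\ell)^2)$ such blocks, so the theorem then follows from \eqref{eq:marm}.

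Let $P_1,P_2$ violate the conclusion, and let $W=B_{(h+1/2)n}$. For a set $S$ of blocks, define a graph $H_S$ on the $+$ sites of $W$ as follows. Start with all pairs at distance $1$, and delete those with an endpoint in a block of $S$, except for the steps of $P_1$ and $P_2$.

Let $S_0$ be the set of defective blocks meeting $W$. A shortest path from $P_1$ to $P_2$ in $H_{S_0}$ would use no step of $P_1$ or $P_2$, so it would avoid the defective blocks. Hence $P_1$ and $P_2$ are disconnected in $H_{S_0}$. Let $S\subseteq S_0$ be minimal for inclusion among the sets with this property, and let $\mathcal C_1$, $\mathcal C_2$ be the components of $P_1$, $P_2$ in $H_S$. For each $y\in S$, some path joins $P_1$ to $P_2$ in $H_{S\setminus\{y\}}$. Looking at its first and last steps outside $H_S$, we see that
\begin{equation}\label{eq:both}
\text{both $\mathcal C_1$ and $\mathcal C_2$ contain a site within distance $1$ of the block $y$.}
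\end{equation}

Since $P_1$ and $P_2$ are $+$-connected in $B_{hn}$, some $b\in S$ meets $B_{hn}$. We claim that $\marm(b;16,2^j)$ occurs, with passage blocks $S\cap A_{16,2^j}(b)$. Let $y\in S$, and let $A_{r,s}(y)\subseteq A_{16,2^j}(b)\setminus S$. The annulus $A=A_{\ell r,\ell s}(\ell y)$ is contained in $W$, and all its sites belong to blocks of $A_{r,s}(y)$. So no pair inside $A$ has been deleted. By \eqref{eq:both}, each $\mathcal C_i$ meets $B_{\ell r}(\ell y)$. Its diameter is at least $n/8>2\ell s$, so it also leaves $B_{\ell s}(\ell y)$. Therefore $\mathcal C_1$ and $\mathcal C_2$ both cross $A$. They are not $+$-connected in $A$, because they are distinct components of $H_S$. This is the event $\arm(\ell y;\ell r,\ell s)$, and the claim is proved.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We first combine the two previous sections to obtain Theorem~\ref{thm:main} and its geometric consequences, and then turn to the incipient infinite cluster.

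\subsection{Macroscopic connections}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\ve<\frac58$, and we set $a=\frac{21}8-\ve$. By Proposition~\ref{prop:seed}, there exist $\theta$ and $\ell$ such that the events $D_b:=\good_{p,\theta}(\ell b,\ell)^c$ form a defect field of density $\delta_a$. The sites outside defective blocks are then exactly the regular sites at scale $\ell$. Let $n\ge2^{10}\ell$. It is enough to show that the event in Theorem~\ref{thm:cut} implies $\good_p(n)$.

For (G2), let $P_1,P_2$ be $p$-paths in $B_{4n}$, with diameters at least $n/4$, which are $+$-connected in $B_{4n}$. We may assume that they are disjoint. Then a $+$ path of regular sites joins them in $B_{9n/2}$. By Lemma~\ref{lem:follow}, using part (i) at both ends, $P_1$ and $P_2$ are $p$-connected in $B_{9n/2+6\ell}\subseteq B_{5n}$.

For (G1), consider a $+$ path from $y\in B_n$, stopped when it reaches distance $n$ from $y$. It lies in $B_{2n}$. Let $P_1$ be its initial part, up to distance $\lceil n/8\rceil$ from $y$, and define $P_2$ in the same way from the other end. These two paths are at distance at least $0.7n$ from each other, and a $+$ path of regular sites joins them in $B_{5n/2}$. By Lemma~\ref{lem:follow}, it is followed at distance $6\ell$ by a $p$-path. That $p$-path lies in $B_{3n}$, is $+$-connected to $y$ there, and has diameter at least $0.7n-12\ell\ge n/2$.

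The statement for other domains and boundary conditions follows from mixing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clusters}]
By Theorem~\ref{thm:main} and a union bound, all sites of $B_n$ are regular at scale $r$, with $\theta=\frac12$, except with probability at most
\[ C(n/r)^2\,r^{-5/8+\ve}\le C'\,n^{2-21\upsilon/8+\ve}. \]
The exponent is negative for small $\ve$, since $\upsilon>\frac{16}{21}$. Part (i) now follows from Lemma~\ref{lem:follow}.

For a $+$ cluster as in (ii), Lemma~\ref{lem:follow}(ii) shows that all the paths $Q_y$, for $y$ in this cluster, belong to a single $p$-cluster. This $p$-cluster has diameter at least $r/2$ and comes within distance $4r$ of every $y$. By Lemma~\ref{lem:follow}(i), there is no other one with diameter at least $r/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loops}]
Let $p=1-t>p_c$ and $\ell=\lfloor\kappa n\rfloor$, where $\kappa>0$ is small in terms of $A$ and $A'$. The set $nA$ meets a bounded number of blocks. By Theorem~\ref{thm:main}, all its sites are regular at scale $\ell$, both for $\sigma$ and for $-\sigma$, except with probability at most $Cn^{-5/8+\ve}$.

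If $\cur_0$ does not cross $nA'$, then by duality there is a circuit of constant sign, within distance $2$ of $nA'$, which separates the boundary components of $nA$. Say that its sign is $+$. By Lemma~\ref{lem:follow}, it is followed at distance $6\ell$ by a closed $p$-path. For small $\kappa$, this closed path lies in the interior of $nA$, and it is homotopic to the circuit there. No edge of $\cur_t$ crosses a $p$-open edge, so $\cur_t$ does not cross $nA$.
\end{proof}

\subsection{The incipient infinite cluster}

\begin{proof}[Proof of Theorem~\ref{thm:iic}]
Let $\nu_N$ denote $\PP$ conditioned on a $+$ path from $0$ to distance $N$. Let $E$ depend on $B_m$, with $m$ large and $N\ge5m$, and let $F$ be the event that a $+$ path crosses $A_{2m+1,N}$. Gluing two arms with a circuit in $A_{3m,4m}$, by FKG and RSW, gives $\pi(N)\ge c\,\pi(5m)\,\PP(F)$. Combining this with \eqref{eq:mix}, we obtain
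\begin{equation}\label{eq:cond}
\nu_N(E)\le C\,\PP(E)/\pi(5m).
\end{equation}
Let $p>p_c$ and $n_k=2^k$. Since $\pi(n)\ge\pi_{p_c}(n)\ge cn^{-1/8}$, Theorem~\ref{thm:main} and \eqref{eq:cond} imply
\begin{equation}\label{eq:summable}
\nu_N\big(\good_p(n_k)^c\big)\le C\,2^{-k/3}\quad\text{whenever }N\ge25n_k.
\end{equation}

Suppose that $\good_p(n_k)$ occurs for $k_0\le k\le k_1$, and that a $+$ path goes from $0$ to distance $n_{k_1}$. For each such $k$, (G1) provides a $p$-path $Q_k\subseteq B_{3n_k}$, of diameter at least $n_k/2$, which is $+$-connected to $0$ in $B_{3n_k}$. By (G2) at scale $n_{k+1}$, the paths $Q_k$ and $Q_{k+1}$ are $p$-connected. Hence,
\begin{equation}\label{eq:long}
\text{the $+$ cluster of $0$ contains a $p$-cluster that meets $B_{3n_{k_0}}$ and has diameter at least $n_{k_1}/2$.}
\end{equation}

(i) Fix $k_0$ such that the bounds in \eqref{eq:summable}, summed over $k\ge k_0$, add up to at most $\frac12$. For large $n$, choose $k_1$ with $8n\le n_{k_1}<16n$, and let $N=400n$. By \eqref{eq:long}, with $\PP$-probability at least $\frac12\pi(400n)$, a $p$-path goes from $B_{3n_{k_0}}$ to distance $n$ from the origin. By FKG, requiring in addition that all edges of $B_{3n_{k_0}}$ be $p$-open costs a factor depending only on $p$. Thus $\pi_p(n)\ge c(p)\,\pi(400n)$. Finally, $\pi(400n)\ge c\,\pi(n)$ by FKG and RSW. The upper bound is obvious.

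(ii) Under $\nu$, the variables $U_e$ are still i.i.d.\ and independent of $\sigma$, and the bounds \eqref{eq:cond} and \eqref{eq:summable} pass to the limit. By the Borel--Cantelli lemma, $\nu$-almost surely $\good_p(n_k)$ occurs for all large $k$. The paths $Q_k$ then belong to an infinite $p$-cluster, contained in the $+$ cluster of the origin. If that $+$ cluster contained two infinite $p$-clusters, they would violate (G2) at scale $n_k$ for all large $k$. This proves the claim for $p>p_c$.

At $p_c$, let $x\in\ZZ^2$. By \eqref{eq:cond} and the one-arm estimates,
\[ \nu\big(\text{a $p_c$-path goes from $x$ to distance $n$}\big)\le C_x\,n^{-\frac18+\frac5{96}+o(1)}, \]
which tends to $0$ as $n\to\infty$. So there is $\nu$-almost surely no infinite $p_c$-cluster. The value of the critical parameter follows by monotonicity in $p$ and Fubini's theorem.
\end{proof}

\end{document}
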